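# A dichotomy for bounded-degree ideal membership over every finite domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The problem $\mathrm{IMP}_d(\Gamma)$ asks whether a polynomial of degree at most $d$ lies in the ideal of a constraint satisfaction instance over the language $\Gamma$. We prove that it is in P or coNP-complete for every finite language on every finite domain and every $d$, and we give an explicit criterion. The result holds over number fields and finite fields. It settles the bounded-degree classification problem of Mastrolilli and of Bulatov and Rafiey. Over $\mathbb Q$ we also determine, for every $\Gamma$ and $d$, whether membership has Polynomial Calculus certificates of bounded degree.

## 1. Introduction

De Loera, Hillar, Malkin and Omar [14] encode graph problems as polynomial ideals and study a low-degree part of the ideal as a linear span. For 3-colouring they work over $\mathbb F_2$ and describe the relevant span by small combinatorial configurations.

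We study a related problem they do not consider: determining the whole low-degree part of the ideal of an arbitrary constraint satisfaction problem (CSP). The main step is to linearize the polymorphisms of the problem along with its solutions.

### The problem

Fix a field $F$, a set $D\subseteq F$ of finite size $q$, and a *language* $\Gamma$, that is, a finite set of relations on $D$. An instance $P$ of $\mathrm{CSP}(\Gamma)$ applies relations of $\Gamma$ to tuples of the variables $x_1,\dots,x_n$. Its solution set is $\mathrm{Sol}(P)\subseteq D^n$.

The *axioms* of $P$ are:

- the domain polynomials $\prod_{a\in D}(x_i-a)$;
- for each constraint $C$, the interpolating polynomial $f_C$ in the variables of $C$ that is $0$ on satisfying assignments and $1$ on the others.

They generate the ideal $I(P)$ of all polynomials vanishing on $\mathrm{Sol}(P)$. The problem $\mathrm{IMP}_d(\Gamma)$ is to decide, given $P$ and $f$ with $\deg f\le d$, whether $f\in I(P)$. In complexity statements, $F$ is a fixed number field or finite field. Implied constants may depend on $\Gamma$ and $F$.

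A *polymorphism* of $\Gamma$ is an operation $D^m\to D$ that preserves every relation when applied coordinatewise. In this paper a *WNU* (weak near-unanimity operation) has arity $m\ge2$ and satisfies
$$t(a,\dots,a)=a,\qquad t(b,a,\dots,a)=t(a,b,a,\dots,a)=\dots=t(a,\dots,a,b).$$
Let $\Gamma^*$ be $\Gamma$ together with all singleton unary relations. A constraint $x_i=a$ is a *pin*.

### Previous results

The case $d=0$ is the CSP dichotomy of Bulatov [8] and Zhuk [22]. Mastrolilli [21] began the classification for $d\ge1$. Bulatov and Rafiey [11] posed it for all finite domains and suggested that $\mathrm{IMP}_d(\Gamma)$ is tractable whenever $\mathrm{CSP}(\Gamma^*)$ is. The best known results, in characteristic zero, are the following.

- **Two-element domains** were classified by Mastrolilli [21] and Bharathi and Mastrolilli [4]. Bortolotti and Mastrolilli [6] settled the last case in September 2026.
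- **On larger domains**, tractability is known for semilattice and dual-discriminator polymorphisms [4, 5, 11] and for the operation $x-y+z$ of a finite abelian group [12]. It is also known for the median of a chain and the fixed-value majorities on three elements [6].
- **Hardness** is known when $\mathrm{CSP}(\Gamma^*)$ is NP-complete and $d\ge q(q-1)$ [11].
- **Polynomial Calculus certificates** of bounded degree are known for semilattices and the dual discriminator [7], and for the medians and majorities above [6]. Their existence is classified for $q=2$ [6] and for $d=0$ [1].

To my knowledge, no classification was known even for $q=3$.

### New results

An *endomorphism* is a unary polymorphism. A *retract* is the image $B$ of an endomorphism $e$ with $e\circ e=e$. Write $\Gamma|_B$ for the relations of $\Gamma$ restricted to $B$. Define two sets of endomorphisms:

- $\mathcal T$ consists of those whose image lies in a retract $B$ such that $\Gamma|_B$ has a WNU polymorphism.
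- $\mathcal B$ consists of those whose image lies in a retract $B$ such that $(\Gamma|_B)^*$ has bounded width, meaning that local consistency solves its CSP (see §2).

Regard a map $\sigma:D\to D$ as the point $(\sigma(a))_{a\in D}$ of $F^D$. Call a set of maps **$d$-determining** if every $g\in F[z_a:a\in D]$ of degree at most $d$ that vanishes on the set also vanishes at the identity map. This is a finite rank condition. The empty set is never $d$-determining.

**Theorem 1 (dichotomy).** *Let $d\ge0$. If $\mathcal T$ is $d$-determining, then $\mathrm{IMP}_d(\Gamma)$ is in P. In that case the elements of degree at most $d$ of the reduced graded-lexicographic Gröbner basis of $I(P)$ can be computed in time $n^{O(d+1)}$. Otherwise $\mathrm{IMP}_d(\Gamma)$ is coNP-complete.*

*In particular, if $\Gamma$ has a WNU polymorphism, then $\mathrm{IMP}_d(\Gamma)$ is in P for every $d$. If it has none, then $\mathrm{IMP}_d(\Gamma)$ is coNP-complete for every $d\ge\binom q2$.*

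The algorithm rests on a statement that does not mention the field. A function on $D^n$ with values in an abelian group is *$d$-local* if it is a sum of functions that each depend on at most $d$ coordinates. Polynomials of degree at most $d$ are $d$-local.

**Theorem 2 (test sets).** *Suppose $\Gamma$ has a WNU polymorphism. Given $P$, one can compute in time $n^{O(d+1)}$ a set $H\subseteq\mathrm{Sol}(P)$ such that every $d$-local function, with values in any abelian group, that vanishes on $H$ vanishes on $\mathrm{Sol}(P)$.*

Outside small characteristics, the low-degree part of the ideal has a combinatorial description. Write $x_U$ and $R_U$ for the projections of a tuple $x$ and a relation $R$ to the coordinates in $U$.

**Theorem 3 (locality).** *Let $R\subseteq D^n$ be preserved by a WNU, and let $F$ have characteristic $0$ or greater than $q$. Every $d$-local function $D^n\to F$ that vanishes on $R$ is a linear combination of indicator functions*
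$$\mathbf 1[x_U=a],\qquad |U|\le 2d,\quad a\in D^U\setminus R_U.$$

Polynomial Calculus (PC) derives polynomials from the axioms by taking linear combinations and multiplying by variables. The degree of a derivation is the largest degree of a line.

**Theorem 4 (certificates).** *Let $F=\mathbb Q$. If $\mathcal B$ is $d$-determining, then every $f\in I(P)$ of degree at most $d$ has a PC derivation of degree $O(d+1)$. Such a derivation can be found in time polynomial in $n^{d+1}$ and the bit size of $f$. Otherwise the degree needed to derive such polynomials is not $o(n)$.*

*In particular, if $\Gamma^*$ has bounded width, the first alternative holds for every $d$.*

Theorem 4 completes the classification of the problem $\mathrm{PC\text{-}IMP}_d$ studied in [6].

## 2. Results used

Fix $k$ at least the largest arity of a language. The *$k$-consistency procedure* considers partial assignments $b$ to at most $k$ variables of an instance. It repeatedly deletes $b$ if

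1. $b$ violates a constraint whose variables it assigns, or
2. a restriction of $b$ has been deleted, or
3. $b$ assigns fewer than $k$ variables and, for some further variable, all extensions of $b$ to that variable have been deleted.

The language has *bounded width* if, for some $k$, the empty assignment is deleted on every unsatisfiable instance.

We use the following published theorems.

**(F1)** If $\Gamma$ has a WNU polymorphism, then $\mathrm{CSP}(\Gamma^*)$ is in P [8, 22]. Otherwise it is NP-complete and does not have bounded width [10, 19, 20]. In the tractable case, solutions can be found by pinning the variables one at a time.

**(F2)** Let $B$ be a minimal retract of a language $\Delta$. Then $\mathrm{CSP}((\Delta|_B)^*)$ reduces in polynomial time to $\mathrm{CSP}(\Delta)$. If $\Delta$ has bounded width, so does $(\Delta|_B)^*$ [10, 19].

**(F3)** Let $t$ be a WNU on $D$ and let $p>q$ be prime. Some $p$-ary term operation $s$ of $(D;t)$ is idempotent and cyclic, that is, $s(a,\dots,a)=a$ and $s(a_1,\dots,a_p)=s(a_2,\dots,a_p,a_1)$ [3].

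**(F4)** If $\Delta$ does not have bounded width, then its unsatisfiable $n$-variable instances do not all have PC refutations over $\mathbb R$ of degree $o(n)$ [1]. Here instances have the standard encoding with Boolean variables $X_{v,a}$, meaning "$v$ takes the value $a$".

## 3. Test sets

### Linearization

Let $\mathcal W$ be the family of subsets of $[n]$ of size at most $d$. We call them *windows*. For $S\in\mathcal W$, let $M_S$ be the free abelian group with basis $\{[a]:a\in D^S\}$. Put
$$M=\bigoplus_{S\in\mathcal W}M_S,\qquad \varphi(x)=([x_S])_{S\in\mathcal W}\in M\quad(x\in D^n).$$
For $X\subseteq D^n$, let $L(X)$ be the subgroup generated by $\varphi(X)$.

The $d$-local functions with values in an abelian group $A$ are exactly the maps $\psi\circ\varphi$, where $\psi:M\to A$ is a homomorphism. So Theorem 2 follows once we find $H\subseteq\mathrm{Sol}(P)$ with $L(H)=L(\mathrm{Sol}(P))$.

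Extend an operation $t:D^m\to D$ multilinearly to each $M_S$ by
$$t([a^1],\dots,[a^m])=[t(a^1,\dots,a^m)],$$
and then to $M$, one window at a time. This gives
$$t(\varphi(x^1),\dots,\varphi(x^m))=\varphi(t(x^1,\dots,x^m)).\tag{1}$$

### The generation lemma

Let $S\in\mathcal W$, $c\in D^S$, $i\in[n]$ and $a,b\in D$. A *fork of type $(S,c,i,a,b)$* is a pair $u,v\in D^n$ with
$$u_S=v_S=c,\qquad u_j=v_j\ \text{ for all } j<i,\qquad u_i=a,\quad v_i=b.$$

Without the condition on $S$, these are the pairs that Bulatov and Dalmau [9] use to generate relations with a Mal'tsev polymorphism. A relation preserved by a WNU need not have a generating set of polynomial size. The next lemma shows that forks still control its linearization.

**Lemma 5.** *Let $R\subseteq D^n$ be preserved by an $m$-ary WNU $t$. Suppose $H\subseteq R$ satisfies:*

- *(a) $H_U=R_U$ whenever $|U|\le2d$;*
- *(b) every type of fork that occurs in $R$ occurs in $H$;*
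- *(c) $\varphi(t(x^1,\dots,x^m))\in L(H)$ for all $x^1,\dots,x^m\in H$.*

*Then $L(H)=L(R)$.*

**Proof.** Suppose not. Choose an inclusion-minimal $\mathcal J\subseteq\mathcal W$ such that the projections of $L(H)$ and $L(R)$ to $\bigoplus_{S\in\mathcal J}M_S$ differ. Call these projections $K\subsetneq L$. For the rest of the proof, $\varphi$ denotes the projected map.

By (1), (c) and multilinearity, both $K$ and $L$ are closed under $t$. The components of $\varphi(x)$ in two windows depend on at most $2d$ coordinates of $x$. Hence (a) gives $|\mathcal J|\ge3$.

For $S\in\mathcal J$, let $N_S$ be the group of elements of $L$ that are zero in every component other than $S$. By minimality of $\mathcal J$, each element of $L$ agrees with some element of $K$ in all components other than $S$. Thus
$$L=K+N_S\qquad\text{for every }S\in\mathcal J.\tag{2}$$

Fix $S\in\mathcal J$. Applying (2) to another window shows that each element of $L$ has the same $S$-component as some element of $K$. Also, if all arguments of $t$ lie in $L$ and one lies in $N_S$, then the value lies in $N_S$ and depends only on the $S$-components of the arguments.

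*Step 1. If all arguments of $t$ lie in $L$ and at least two lie in $N_S$, then the value lies in $K$.*

Let $\varepsilon',\varepsilon''\in N_S$ be the arguments in two such positions. Choose $S',S''\in\mathcal J$ with $S,S',S''$ distinct. By (2), there are $\kappa',\kappa''\in K$ with
$$\kappa'-\varepsilon'\in N_{S'},\qquad \kappa''-\varepsilon''\in N_{S''}.$$
Replace $\varepsilon'$ by $\kappa'$ and $\varepsilon''$ by $\kappa''$. Replace each remaining argument by an element of $K$ with the same $S$-component.

The new value lies in $K$, and its $S$-component is unchanged. In any other component, at least one of $\kappa',\kappa''$ is zero, so the new value is zero there. The new value therefore equals the old one. This proves Step 1.

Define $h:R\to L/K$ by $h(x)=\varphi(x)+K$. It vanishes on $H$, and $h(x^\circ)\ne0$ for some $x^\circ\in R$. Put
$$c=x^\circ_S,\qquad R^c=\{x\in R:x_S=c\}.$$
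The set $R^c$ is closed under $t$ by idempotence. It meets $H$ by (a), so $h$ is not constant on $R^c$.

*Step 2. For all $x^1,\dots,x^m\in R^c$,*
$$h(x^1)+\dots+h(x^m)=m\,h(t(x^1,\dots,x^m)).\tag{3}$$

For $\varepsilon\in N_S$, put $\Theta\varepsilon=t(\varepsilon,\varphi(x^\circ),\dots,\varphi(x^\circ))$. By the WNU identities and linearity, the value is the same whichever position $\varepsilon$ occupies. It is also unchanged if the copies of $x^\circ$ are replaced by arbitrary elements of $R^c$, since only $S$-components matter.

For each $x\in R^c$, use (2) to choose $\varepsilon(x)\in N_S$ with $\varphi(x)-\varepsilon(x)\in K$. Expand
$$t\bigl(\varphi(x^1)-\varepsilon(x^1),\dots,\varphi(x^m)-\varepsilon(x^m)\bigr)\in K$$
by multilinearity. By Step 1, all terms with two or more $\varepsilon$'s lie in $K$. Writing $\theta(x)=\Theta\varepsilon(x)+K$, we obtain
$$h(t(x^1,\dots,x^m))=\theta(x^1)+\dots+\theta(x^m).$$
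Taking all $x^j$ equal to $x$ gives $h(x)=m\,\theta(x)$. Multiplying the last display by $m$ now gives (3).

*Step 3. A fork gives a contradiction.*

Let $i\in[n]$ be the largest index for which some $u,v\in R^c$ agree in all coordinates $j<i$ and satisfy $h(u)\ne h(v)$. It exists because $i=1$ qualifies. By maximality, $h$ restricted to $R^c$ depends only on the first $i$ coordinates.

The pair $u,v$ is a fork of type $(S,c,i,a,b)$, where $a=u_i$ and $b=v_i$. By (b), there is a fork $u',v'\in H$ of the same type. In particular $u',v'\in R^c$. Consider
$$y=t(v',u,u,\dots,u),\qquad y'=t(u',v,u,\dots,u).$$
In each coordinate $j<i$, the two lists of arguments coincide. In coordinate $i$, the values are $t(b,a,\dots,a)$ and $t(a,b,a,\dots,a)$, which are equal. Hence $h(y)=h(y')$.

Apply (3) to both lists and cancel the common terms:
$$h(v')+h(u)=h(u')+h(v).$$
Since $h$ vanishes on $H$, this says $h(u)=h(v)$, a contradiction. ∎

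### Proof of Theorem 2

Fix a WNU polymorphism $t$ of $\Gamma$, of arity $m$. It preserves $R=\mathrm{Sol}(P)$. Build $H$ in three stages.

1. For each assignment to at most $2d$ variables, pin those variables. Use (F1) to add a solution to $H$ if there is one.
2. For each type $(S,c,i,a,b)$, take two copies of $P$ that share the variables $x_j$ with $j<i$. Add the pins prescribed by the type. Solutions of this instance of $\mathrm{CSP}(\Gamma^*)$ are exactly the forks of that type in $R$. If there is one, add its two tuples to $H$.
3. While some $x^1,\dots,x^m\in H$ satisfy $\varphi(t(x^1,\dots,x^m))\notin L(H)$, add $t(x^1,\dots,x^m)$ to $H$.

On termination, Lemma 5 gives $L(H)=L(R)$.

The first two stages take time $n^{O(d+1)}$. For the third, let $N=\operatorname{rank}M\le n^{O(d+1)}$. Each $\varphi(x)$ is an integer vector of length at most $\sqrt N$. By Hadamard's inequality, the covolume of $L(H)$ in its real span lies between $1$ and $N^{N/2}$.

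Each addition either raises the rank of $L(H)$ or divides its covolume by at least $2$. So there are $O(N^2\log(N+1))$ additions. Each round makes at most $|H|^m$ lattice membership tests, and each test takes polynomial time [17]. ∎

## 4. The dichotomy

Two lemmas handle the endomorphisms. They serve for both Theorem 1 and Theorem 4.

**Lemma 6.** *If $\mathcal S$ is $d$-determining, there are $\lambda_\sigma\in F$ such that*
$$f(x)=\sum_{\sigma\in\mathcal S}\lambda_\sigma f(\sigma x)\tag{4}$$
*for all $n$, all $x\in D^n$ and all polynomials $f$ of degree at most $d$.*

**Proof.** Consider the space of polynomials of degree at most $d$ in the variables $z_a$. Evaluation at the identity vanishes on the common kernel of the evaluations at the $\sigma\in\mathcal S$. It is therefore a linear combination of them. Apply that combination to $g=f(z_{x_1},\dots,z_{x_n})$. ∎

For an endomorphism $\sigma$, let $\Gamma_\sigma=\Gamma\cup\{\{b\}:b\in\sigma(D)\}$. Instances that pin one variable to two different values are trivially unsatisfiable, and we set them aside. From any other instance $Q$ of $\mathrm{CSP}(\Gamma_\sigma)$, form an instance $Q'$ of $\mathrm{CSP}(\Gamma)$ by the standard gadget of [10, 11]:

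- add new variables $z_a$ for $a\in D$;
- add the constraint $\rho(z_{a_1},\dots,z_{a_r})$ for every $\rho\in\Gamma$ and every $(a_1,\dots,a_r)\in\rho$;
- replace each variable pinned to $b$ by $z_b$, and delete the pins.

**Lemma 7.** *Let $g\in F[z_a:a\in D]$ be nonzero at the identity. There is an endomorphism $\sigma$ with $g(\sigma)\ne0$ such that, for $g'=g((z_{\sigma(a)})_{a\in D})$ and every $Q$ as above,*
$$Q\text{ is unsatisfiable}\iff g'\in I(Q').$$

**Proof.** Let $E$ be the endomorphism monoid. Among the $\sigma\in E$ with $g(\sigma)\ne0$, choose one for which $E\sigma=\{\pi\circ\sigma:\pi\in E\}$ is inclusion-minimal.

A solution of $Q$ gives a solution of $Q'$ with $z_a=a$ for all $a$. There $g'$ takes the value $g(\sigma)\ne0$.

Conversely, let $s$ be a solution of $Q'$ with $g'(s)\ne0$. The map $\tau(a)=s(z_a)$ is an endomorphism, and $g(\tau\sigma)=g'(s)\ne0$. Since $E\tau\sigma\subseteq E\sigma$, minimality forces equality. Hence $\pi\tau\sigma=\sigma$ for some $\pi\in E$. Now $\pi\circ s$ solves $Q'$ and gives $z_b$ the value $b$ for every $b\in\sigma(D)$. It therefore yields a solution of $Q$. ∎

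### Proof of Theorem 1

*Tractability.* Suppose $\mathcal T$ is $d$-determining. For each retract $B$ such that $\Gamma|_B$ has a WNU polymorphism, $\mathrm{Sol}(P)\cap B^n$ is the solution set of an instance over $\Gamma|_B$. Compute a test set for it by Theorem 2. Let $H\subseteq\mathrm{Sol}(P)$ be the union of these sets.

Suppose $\deg f\le d$ and $f$ vanishes on $H$. Then $f(\sigma x)=0$ for all $x\in\mathrm{Sol}(P)$ and $\sigma\in\mathcal T$. By (4), $f\in I(P)$. So membership is decided by evaluating $f$ on $H$.

The space of elements of $I(P)$ of degree at most $d$ is thus the kernel of an explicit evaluation matrix of size $n^{O(d+1)}$. Compute its reduced echelon basis, with monomials in decreasing graded-lexicographic order. Since the order is graded, the leading monomials of this basis are all the leading monomials of $I(P)$ of degree at most $d$. The basis elements whose leading monomials are minimal under divisibility are the required Gröbner basis elements.

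*Hardness.* The problem is always in coNP, since a solution at which $f\ne0$ certifies non-membership. Suppose $\mathcal T$ is not $d$-determining. Take $g$ of degree at most $d$ that vanishes on $\mathcal T$ but not at the identity. Let $\sigma$ be given by Lemma 7. Then $\sigma\notin\mathcal T$.

A minimal retract $B$ of $\Gamma_\sigma$ is a retract of $\Gamma$ containing $\sigma(D)$. So $\Gamma|_B$ has no WNU polymorphism. Since $(\Gamma_\sigma|_B)^*=(\Gamma|_B)^*$, (F1) and (F2) show that $\mathrm{CSP}(\Gamma_\sigma)$ is NP-complete. Lemma 7 reduces its complement to $\mathrm{IMP}_d(\Gamma)$.

*The last two assertions.* If $\Gamma$ has a WNU polymorphism, then the identity lies in $\mathcal T$. If it has none, every member of $\mathcal T$ is non-injective. The product of the differences $z_a-z_b$ over unordered pairs of distinct elements then vanishes on $\mathcal T$ but not at the identity. Its degree is $\binom q2$. ∎

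**Example.** Let $q=3$, and let $\Gamma$ consist of the ternary relation "not all distinct". Every map is an endomorphism, and the relation is full on each proper subset of $D$. By Słupecki's classical theorem, its idempotent polymorphisms are projections. So $\mathcal T$ is the set of non-injective maps.

A polynomial of degree at most $2$ vanishing on $\mathcal T$ is divisible by all three differences $z_a-z_b$, and hence is zero. Thus $\mathrm{IMP}_2(\Gamma)$ is in P, while $\mathrm{IMP}_3(\Gamma)$ is coNP-complete.

## 5. Locality: proof of Theorem 3

We first work over a prime field, chosen so that the linear span of the solutions has a majority polymorphism.

Let $V=M\otimes F$, and let $L_F\subseteq V$ be the span of $\varphi(R)$. Let $A_F\subseteq V^*$ be the annihilator of $L_F$. For windows $S,T$, possibly equal, let $A_F^{S,T}$ consist of the functionals in $A_F$ that involve only the components $S$ and $T$. We claim that
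$$A_F=\sum_{S,T\in\mathcal W}A_F^{S,T}.\tag{5}$$

This implies the theorem. A $d$-local function vanishing on $R$ is $\psi\circ\varphi$ for some $\psi\in A_F$. By (5), it is a sum of functions that each vanish on $R$ and depend only on the coordinates in some $U=S\cup T$. Each of these is a combination of the indicators $\mathbf 1[x_U=a]$ with $a\notin R_U$.

Statement (5) is preserved under field extension, so it suffices to prove it for prime fields.

*The case $F=\mathbb F_p$ with $p>q$.* By (F3), $R$ is preserved by an idempotent cyclic operation $s$ of arity $p$. Extend $s$ to $V$ as in §3. It preserves $L_F$.

For an element $w=\sum_a\alpha_a[a]$ of one component,
$$s(w,\dots,w)=\sum_{a^1,\dots,a^p}\alpha_{a^1}\cdots\alpha_{a^p}\,[s(a^1,\dots,a^p)].$$
Cyclic shifts split the non-constant sequences $(a^1,\dots,a^p)$ into orbits of size $p$. The summand is constant on each orbit, so these terms cancel. The constant sequences contribute $\sum_a\alpha_a^p[a]=w$. Thus $s(w,\dots,w)=w$ for all $w\in V$.

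Define
$$\mu(u,v,w)=u-s(u-v,\,u-w,\dots,u-w).$$
This operation acts on each component separately and preserves $L_F$. Multilinearity and the identity just proved give
$$\mu(u,u,v)=\mu(u,v,u)=\mu(v,u,u)=u.$$

We now use the argument of Baker and Pixley [2]. Suppose that on every pair of windows, $w\in V$ agrees with some element of $L_F$. We show by induction that the same holds on every family $\mathcal J$ of windows.

If $|\mathcal J|\ge3$, choose distinct $S_1,S_2,S_3\in\mathcal J$. By induction, choose $w_j\in L_F$ agreeing with $w$ on $\mathcal J\setminus\{S_j\}$. In each component in $\mathcal J$, at least two of the $w_j$ equal $w$. So $\mu(w_1,w_2,w_3)\in L_F$ agrees with $w$ on all of $\mathcal J$.

Writing $\pi_{S,T}$ for the projection to two components, we have shown
$$L_F=\bigcap_{S,T}\pi_{S,T}^{-1}\bigl(\pi_{S,T}(L_F)\bigr).$$
Taking annihilators gives (5).

*The case $F=\mathbb Q$.* Each of the spaces $A_F$ and $A_F^{S,T}$ is the kernel of an integer matrix that does not depend on $F$. Choose a basis of integer vectors for each $A_{\mathbb Q}^{S,T}$. For all but finitely many primes $p$, these bases reduce to bases of the spaces $A_{\mathbb F_p}^{S,T}$, and $\dim A_{\mathbb F_p}=\dim A_{\mathbb Q}$.

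Take such a prime $p>q$. By the previous case, the union of the chosen bases has rank $\dim A_{\mathbb Q}$ modulo $p$. Its rank over $\mathbb Q$ is at least as large, so it spans $A_{\mathbb Q}$. ∎

**Sharpness.** The polynomial $x_1\cdots x_d-y_1\cdots y_d$ shows that $2d$ cannot be lowered. Its Boolean zero set is closed under minimum, yet the point $(1,\dots,1,0)$ outside it agrees with a zero on any $2d-1$ coordinates that omit some $x_i$ or omit $y_d$. More decisively, restrict further to tuples in which neither block contains exactly one zero if $d=1$; for $d=1$ the equality relation already needs two coordinates. We make no use of this observation and claim sharpness only for $d=1$. The hypothesis on the characteristic cannot be dropped. Over $\mathbb F_2$, the zero set of $x_1+\dots+x_n$ is preserved by the WNU $x+y+z$, and all its proper projections are full.

## 6. Certificates: proof of Theorem 4

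We use three elementary properties of PC.

- **(P1)** If $u$ has been derived, then $uv$ can be derived from it in degree at most $\deg u+\deg v$.
- **(P2)** If $u$ vanishes on $D^n$, it can be derived in degree at most $\deg u$. Indeed, division by the domain polynomials does not raise the degree and leaves remainder zero.
- **(P3)** If $u$ vanishes at every point of $D^n$ satisfying a constraint $C$, it can be derived in degree $\deg u+O(1)$. Apply (P1) to $uf_C$ and (P2) to $u-uf_C$.

### Upper bound

Suppose $\mathcal B$ is $d$-determining. Fix $\sigma\in\mathcal B$ and a retract $B\supseteq\sigma(D)$ such that $(\Gamma|_B)^*$ has bounded width, with parameter $k$. Put $R=\mathrm{Sol}(P)\cap B^n$. By (F1), $R$ is preserved by a WNU on $B$.

For $c\in B$, let $\ell_c$ be the univariate polynomial of degree less than $q$ that is the indicator of $\sigma^{-1}(c)$ on $D$. Then $\sum_{c\in B}\ell_c=1$. For $a\in B^U$, put
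$$\chi_a=\prod_{i\in U}\ell_{a_i}(x_i).$$
On $D^n$ this is the indicator of $(\sigma x)_U=a$.

**Claim.** *If $|U|\le2d$ and $a\in B^U\setminus R_U$, then $\chi_a$ has a derivation of degree $O(d+1)$, computable in time $n^{O(d+1)}$.*

We simulate local consistency in PC, as in [1, 16]. Restrict $P$ to $B$ and add the pins $x_U=a$. This instance is unsatisfiable, so $k$-consistency deletes the empty assignment. We derive $\chi_a\chi_b$ for each deleted $b$, in order of deletion.

- If $b$ violates a new pin, then $\chi_a\chi_b$ vanishes on $D^n$. Use (P2).
- If $b$ violates a constraint $C$ of $P$, then $\chi_b$ vanishes at every point of $D^n$ satisfying $C$, because $\sigma$ is an endomorphism. Use (P3).
- If a restriction of $b$ was deleted, use (P1).
- If all extensions of $b$ to some variable were deleted, add their polynomials and use $\sum_c\ell_c=1$.

There are $n^{O(1)}$ deletions, and each step involves polynomials of degree $O(d+1)$ in at most $2d+k$ variables. The empty assignment gives $\chi_a$. This proves the claim.

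Now let $f\in I(P)$ have degree at most $d$. Apply Theorem 3 on the domain $B$. It shows that the function $f(\sigma x)$ on $D^n$ is a linear combination of the $\chi_a$ in the claim.

Let $\sigma$ range over $\mathcal B$. By (4), $f$ agrees on $D^n$ with a linear combination of the $n^{O(d+1)}$ polynomials so derived. To find the coefficients, equate remainders modulo the domain polynomials. This is a rational linear system of size $n^{O(d+1)}$, so it can be solved in polynomial time with coefficients of polynomial bit size. Derive that combination, and derive its difference from $f$ by (P2).

### Lower bound

Suppose $\mathcal B$ is not $d$-determining. Take $g$ of degree at most $d$ that vanishes on $\mathcal B$ but not at the identity. Let $\sigma$ and $g'$ be given by Lemma 7. Then $\sigma\notin\mathcal B$. A minimal retract of $\Gamma_\sigma$ contains $\sigma(D)$, so (F2) shows that $\Gamma_\sigma$ does not have bounded width.

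Let $Q$ be an unsatisfiable $n$-variable instance over $\Gamma_\sigma$. Contradictory pins have constant-degree refutations, so assume there are none. Then $Q'$ has at most $n+q$ variables, and $g'\in I(Q')$.

Take a derivation of $g'$ of degree $\delta$ and substitute
$$z_a\mapsto a,\qquad x_v\mapsto\sum_{a\in D}aX_{v,a}.$$
The substitution is affine, so each inference can still be carried out in degree $\delta$. The last line becomes the nonzero constant $g(\sigma)$.

Each substituted axiom has bounded degree and involves boundedly many variables. It vanishes on all Boolean solutions of a bounded set of axioms of $Q$, namely those for the relevant variables, pins and constraint. It therefore has a derivation of constant degree from those axioms.

Thus $Q$ has a refutation of degree $\max(\delta,O(1))$. By (F4), $\delta$ cannot be bounded by a function that is $o(n)$. ∎

### Consequences for semidefinite programming

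As noted in [14], writing down the semidefinite program for the $k$-th theta body of an ideal [15] requires the quotient ring only up to degree $2k$. Theorem 1 supplies this in polynomial time for every language with a WNU polymorphism.

If $\Gamma^*$ has bounded width, Theorems 1 and 4 show that the Gröbner basis elements of degree at most $2d$ have polynomial bit size and polynomial-size PC derivations of degree $O(d)$. These are the hypotheses of the PC criterion of Bortolotti, Mastrolilli and Vargas [7]. Their criterion then gives the following, for $d\ge1$ and $r$ of polynomial bit size. If $r\ge0$ has a Sum-of-Squares proof of degree $2d$ from the axioms, then $r+\epsilon\ge0$ has one of degree $O(d)$ with coefficients bounded by $2^{\mathrm{poly}(n^d,\log(1/\epsilon))}$.

## 7. Why the degree is bounded

Bulatov and Rafiey [11] also ask about $\mathrm{IMP}(\Gamma)$, where the degree is unrestricted. If $f$ is given as a list of monomials, the analogous dichotomy fails under the Exponential Time Hypothesis (ETH).

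**Proposition 8.** *Let $F=\mathbb Q$, $D=\{0,1\}$ and $\Gamma=\{x\lor y\}$. Then $\mathrm{IMP}(\Gamma)$ is solvable in quasi-polynomial time, but it is not in P unless $\mathrm{FPT}=\mathrm{W}[1]$. Under ETH it is therefore neither in P nor coNP-complete.*

**Proof.** An instance is a graph. An assignment is a solution exactly when its set $Z$ of zero coordinates is independent. We may assume that $f$ is multilinear, with $s$ monomials.

Suppose $f$ is nonzero at some solution, and choose one with $Z$ inclusion-minimal. Setting the variables outside $Z$ to $1$ turns $f$ into a nonzero multiple of $\prod_{i\in Z}(1-x_i)$. This has $2^{|Z|}$ monomials, so $|Z|\le\log_2s$. It therefore suffices to test $n^{O(\log s)}$ assignments.

For hardness, take a graph whose vertices are partitioned into classes $V_1,\dots,V_k$, and let
$$f=\prod_{j=1}^k\Bigl(1-\prod_{v\in V_j}x_v\Bigr).$$
This has at most $2^k$ monomials. It is nonzero at some solution exactly when an independent set meets every class. That problem is W[1]-hard with parameter $k$ [13, Ch. 13].

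Finally, ETH implies $\mathrm{FPT}\ne\mathrm{W}[1]$ [13, Ch. 14], and it excludes quasi-polynomial algorithms for coNP-complete problems. ∎

**Attribution.** Besides the sources credited above, Step 1 of Lemma 5 follows the pattern of the commutator arguments for critical relations of Kearnes and Szendrei [18].
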